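\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\P{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fr}{\mathrm{f}}
\newcommand{\wi}{\mathrm{w}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Long range order for the random field Potts model\\ up to the critical temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in dimension three and above the $q$-state Potts model keeps its long range order under a weak random field at every temperature $T$ below the critical temperature $T_c$ of the pure model. For $q\geq 3$ this was known only at sufficiently low temperatures (Ding--Zhuang). The strength of the field may be a fixed power of $T_c-T$, and no moment assumption is needed. The range of temperatures is sharp: above $T_c$ the boundary influence decays exponentially, and at $T_c$ the magnetization tends to zero with the strength of a Gaussian field, even when the pure transition is discontinuous. The proof combines a coarse-grained Ding--Zhuang argument with a local uniqueness estimate for the random-cluster model at a scale polynomial in $1/(T_c-T)$.
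\end{abstract}

\section{Introduction}

Fix integers $d\geq 3$ and $q\geq 2$. On $\Z^d$ we write $u\sim v$ for nearest neighbors, $|v|$ for the $\ell_\infty$-norm and $o$ for the origin, and we set $\Lambda_N=\{v:|v|\leq N\}$. Spins take values in $\Z_q=\{1,\dots,q\}$, whose elements are called colors and are added modulo $q$. The disorder is a family of i.i.d.\ vectors $h_v=(h_{k,v})_{k\in\Z_q}\in\mathbb R^q$, with law $\P$ and expectation $\E$. We assume only that $(h_{k+1,v})_k$ has the same law as $(h_{k,v})_k$. The disorder is called \emph{Gaussian} if all the $h_{k,v}$ are independent standard normal variables. For $\epsilon\geq0$, the random field Potts model (RFPM) with boundary color $j$ has Hamiltonian
\[
H^{j,\Lambda_N,\epsilon h}(\sigma)=-\Big(\sum_{u\sim v,\ u,v\in\Lambda_N}\one_{\sigma_u=\sigma_v}+\sum_{u\sim v,\ u\in\Lambda_N,\ v\notin\Lambda_N}\one_{\sigma_u=j}+\sum_{u\in\Lambda_N}\epsilon h_{\sigma_u,u}\Big),
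\]
and its Gibbs measure $\mu^j_{\beta,\Lambda_N,\epsilon h}$ at inverse temperature $\beta=1/T$ is proportional to $\exp(-\beta H^{j,\Lambda_N,\epsilon h})$. Up to a rescaling, $q=2$ is the random field Ising model (RFIM). Long range order means that the color at the origin remains biased towards the boundary color as $N\to\infty$. For the pure model the bias is measured by
\[
\theta(\beta)=\lim_{N\to\infty}\frac{q\,\mu^1_{\beta,\Lambda_N,0}(\sigma_o=1)-1}{q-1},\qquad\text{and we set}\quad \beta_c=1/T_c=\inf\{\beta:\theta(\beta)>0\}.
\]
By \cite{DRT19}, there is $c>0$ such that
\begin{equation}\label{eq-mean-field}
\theta(\beta_c+t)\geq ct\qquad\text{for all small }t>0.
\end{equation}
We measure the strength of the disorder by
\[
\delta=\E\min\Big\{1,\ \epsilon\max_k|h_{k,o}|\Big\}.
\]
For every law of $h_o$ we have $\delta\to0$ as $\epsilon\to0$, and $\delta\leq q\epsilon$ for Gaussian disorder.

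Imry and Ma \cite{IM75} predicted that discrete order survives a weak random field exactly when $d\geq3$. The planar part of the prediction was proved in \cite{AW90}. Order for the RFIM in $d\geq3$ was proved by renormalization in \cite{Imbrie85,BK88}, at zero and at low temperature respectively. Ding and Zhuang \cite{DZ24} found a Peierls argument for this result and used it to prove order for the Gaussian RFPM when both $T$ and $\epsilon$ are small. Their argument was extended to other low temperature models in \cite{CZLZ25}. For the Gaussian RFIM, Ding, Liu and Xia \cite{DLX24} reached every $T<T_c$, for $\epsilon$ below a threshold whose dependence on $T$ is not quantified, while \cite{DSS23} excludes order for $T>T_c$. The proof in \cite{DLX24} depends on two theorems about the pure Ising model, namely slab percolation \cite{Bodineau05} and exponential mixing \cite{DGR20}. To our knowledge, for $q\geq3$ the low temperature result of \cite{DZ24} has not been extended to the whole ordered phase.

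Our main theorem covers this phase for every $q$.

\begin{theorem}\label{thm-order}
There exist $\kappa,t_0>0$, depending only on $d$ and $q$, such that the following holds. Suppose that $0<t\leq t_0$, $\beta\geq\beta_c+t$ and $\delta\leq t^\kappa$. Then for every $N\geq1$ and $v\in\Lambda_N$, with $\P$-probability at least $1-t^2$,
\[
\mu^1_{\beta,\Lambda_N,\epsilon h}(\sigma_v=k)\leq\frac{1-\theta(\beta-t/2)}{q}+t^2\qquad\text{for all }k\neq1.
\]
In particular, by \eqref{eq-mean-field}, on this event $\mu^1_{\beta,\Lambda_N,\epsilon h}(\sigma_v=1)\geq 1/q+ct$, where $c=c(d,q)>0$.
\end{theorem}

Thus with Gaussian disorder there is long range order whenever
\[
0<T<T_c\qquad\text{and}\qquad\epsilon\leq c\,(T_c-T)^\kappa .
\]
For $q=2$ this gives a power law for the threshold in \cite{DLX24}. An extension to sub-Gaussian disorder was anticipated in \cite{DZ24}, and the theorem shows that no tail condition is needed at all.

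The next two theorems treat the remaining temperatures.

\begin{theorem}\label{thm-high}
For every $\beta<\beta_c$ there is $c=c(d,q,\beta)>0$ such that, if $\delta\leq c$, then for all $N\geq1$, $v\in\Lambda_N$ and $j,j',k\in\Z_q$,
\[
\E\big|\mu^j_{\beta,\Lambda_N,\epsilon h}(\sigma_v=k)-\mu^{j'}_{\beta,\Lambda_N,\epsilon h}(\sigma_v=k)\big|\leq c^{-1}e^{-c(N-|v|)}.
\]
\end{theorem}

\begin{theorem}\label{thm-critical}
Let the disorder be Gaussian. For every $\zeta>0$ there is $c=c(d,q,\zeta)>0$ such that, if $0<\epsilon\leq c$ and $|\beta-\beta_c|\leq c\epsilon^2$, then
\[
\limsup_{N\to\infty}\frac1{|\Lambda_N|}\sum_{v\in\Lambda_N}\sum_{k\in\Z_q}\E\Big(\mu^1_{\beta,\Lambda_N,\epsilon h}(\sigma_v=k)-\frac1q\Big)^2\leq\zeta .
\]
\end{theorem}

Together, the three theorems show that for Gaussian disorder \emph{the magnetization per site stays bounded away from zero as $\epsilon\downarrow0$ if and only if $T<T_c$}.

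\begin{remark}
Suppose that $\theta(\beta_c)>0$, as is the case for large $q$ \cite{LMMRS91}. Then Theorem~\ref{thm-critical} shows that Theorem~\ref{thm-order} is false for $\kappa<1/2$, so a power law is the correct form of the hypothesis. Our $\kappa$ is large and we do not determine the optimal one. We also do not decide whether, for $q\geq3$, the magnetization at $T_c$ is exactly zero for small $\epsilon>0$.
\end{remark}

\section{Overview of the proof}

The idea of \cite{DZ24} is to rotate the spins inside a contour together with the field. The price is a change of the free energy, which the multiscale method of \cite{Chalker83,FFS84} bounds by a small multiple of the size of the contour. Near $T_c$ microscopic contours are not rare, so, as in \cite{DLX24}, we pass to the random-cluster (FK) representation and build contours from bad blocks. We normalize the field so that erasing it only increases weights, erase it near the contour, and rotate each hole of the contour separately. What remains near the contour is exactly an FK measure without field. For this reason we need neither a mixing estimate nor a tail assumption. This is carried out in Section~\ref{sec-order}.

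The only input about the pure model is then that a block is likely to contain a unique large cluster, under every boundary condition. Pisztora \cite{Pisztora96} proved such a statement above the slab percolation threshold. It is known for all $\beta>\beta_c$ for the Ising model \cite{Bodineau05,Severo24} and for real-valued spin models \cite{GKPPS26}. We need it for every $q$ and for blocks of polynomial size, and we prove it in Section~\ref{sec-FK}. We follow the plan of those papers, which is to prove an estimate for the wired measure and transfer it to other boundary conditions. There are four steps.

First, Ginibre's duplication \cite{Ginibre70} and the Cauchy--Schwarz inequality give a quadratic substitute for the inequality of Lebowitz \cite{Lebowitz77}; see \cite{MMP78} for related inequalities for rotators. Integrating it in $\beta$, as in the surface tension argument of \cite{LP81}, we find that large clusters are dense and that nearby points can be joined at polynomial cost. Second, we merge the large clusters by the sprinkling scheme of Benjamini and Tassion \cite{BT17}, with these connections in place of single edges. Third, we repeatedly recouple the wired and free measures, halving the discrepancy between their boundary conditions each time. A non-quantitative comparison of induced boundary conditions appears in \cite{GKPPS26}. Finally, we prove uniqueness without sprinkling by revealing layers as in \cite{Pisztora96}. There a weighted counting argument replaces the use of finite energy, which would cost an exponential factor.

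Theorems~\ref{thm-high} and~\ref{thm-critical} have short separate proofs, given in Section~\ref{sec-converse}.

\section{Local uniqueness at a polynomial scale}\label{sec-FK}

Constants $c,C>0$ depend only on $d$ and $q$ unless stated otherwise, and may change from line to line. Let $\Lambda_n(z)=z+\Lambda_n$ and $\partial\Lambda_n(z)=\{x:|x-z|=n\}$. For $\Sigma\subset\Z^d$, let $E(\Sigma)$ be the set of edges with both endpoints in $\Sigma$, and let $\Sigma^{(n)}=\bigcup_{z\in\Sigma}\Lambda_n(z)$.

An FK measure on a finite graph is specified by couplings $J_e\in(0,\infty]$ and a boundary condition $\xi$, which is a partition of a set of vertices. It gives a set $\omega$ of open edges a probability proportional to $q^{k^\xi(\omega)}\prod_{e\in\omega}p_e\prod_{e\notin\omega}(1-p_e)$. Here $p_e=1-e^{-J_e}$, and $k^\xi(\omega)$ is the number of clusters after each class of $\xi$ is contracted. We write $\phi^\xi_{\Omega,s}$ for the measure on $E(\Omega)$ with $J\equiv s$. The superscripts $\fr$ and $\wi$ denote free and wired boundary conditions, and $\phi^\fr_s,\phi^\wi_s$ are the infinite volume limits. The symbol $\conn$ refers to open paths and ignores the contraction. We use without further comment the FKG inequality, monotonicity in $J$ and $\xi$, the domain Markov property and the Edwards--Sokal coupling; see \cite{Grimmett06}. In particular $\theta(s)=\phi^\wi_s(o\conn\infty)$.

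In Sections~\ref{sec-FK} and~\ref{sec-order} we assume that $t$ is sufficiently small and $\beta\geq\beta_c+t$. We set
\[
\tau=t/10,\qquad\beta_i=\beta-(5-i)\tau\quad(1\leq i\leq4),\qquad\theta=\theta(\beta-t/2),
\]
so that $\theta(\beta_1)\geq\theta\geq ct$. Our scales are
\[
r=\lceil t^{-17}\rceil,\qquad\ell=r^3,\qquad R=r^{8d},\qquad W=r^{10d},\qquad L=r^{24d}.
\]
A quantity is called \emph{negligible} if it is at most $Cr^Ce^{-\sqrt r}$. Let $\mathcal U$ be the event that $[0,L)^d\conn\partial\Lambda_{4L}$ and that all vertices of $\Lambda_{2L}$ which are connected to $\partial\Lambda_{3L}$ are connected to each other inside $\Lambda_{3L}$.

\begin{proposition}\label{prop-unique}
Let $\phi$ be an FK measure on $E(\Lambda_{8L})$ with couplings in $[\beta,\infty]$ and any boundary condition. Then
\[
\phi(\mathcal U)\geq1-e^{-r^{1/3}}\qquad\text{and}\qquad\phi(o\conn\partial\Lambda_{3L})\geq\theta-e^{-r^{1/3}}.
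\]
\end{proposition}

\subsection{A correlation inequality}

In this subsection we identify colors with angles $\alpha_x\in\frac{2\pi}q\Z$ modulo $2\pi$, indexed by a finite set $V$. For $\mathbf m\in\Z^V$ let $\chi_{\mathbf m}=\cos(\mathbf m\cdot\alpha)$.

\begin{lemma}\label{lem-Ginibre}
Let $\langle\cdot\rangle$ and $\langle\cdot\rangle'$ be the averages with weights $\exp(\sum_{\mathbf m}K_{\mathbf m}\chi_{\mathbf m})$ and $\exp(\sum_{\mathbf m}K'_{\mathbf m}\chi_{\mathbf m})$, where the sums are finite and $|K'_{\mathbf m}|\leq K_{\mathbf m}$. Then for all $\mathbf a,\mathbf b\in\Z^V$,
\[
\big(\langle\chi_{\mathbf a}\rangle\langle\chi_{\mathbf b}\rangle'-\langle\chi_{\mathbf b}\rangle\langle\chi_{\mathbf a}\rangle'\big)^2\leq2\big(\langle\chi_{\mathbf a-\mathbf b}\rangle-\langle\chi_{\mathbf a-\mathbf b}\rangle'\big).
\]
In particular $\langle\chi_{\mathbf m}\rangle\geq\langle\chi_{\mathbf m}\rangle'$ for every $\mathbf m$.
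\end{lemma}

\begin{proof}
Let $\alpha,\alpha'$ be independent samples of the two measures. Write $\alpha=u-w$ and $\alpha'=u+w$, where $u_x,w_x\in\frac\pi q\Z$ modulo $2\pi$ and $u_x-w_x\in\frac{2\pi}q\Z$. There are $2^{|V|}$ such representations, and we choose one uniformly. The constraint at $x$ has indicator $\frac12(1+\cos(qu_x)\cos(qw_x))$, and
\[
K\chi_{\mathbf m}(\alpha)+K'\chi_{\mathbf m}(\alpha')=(K+K')\cos(\mathbf m\cdot u)\cos(\mathbf m\cdot w)+(K-K')\sin(\mathbf m\cdot u)\sin(\mathbf m\cdot w).
\]
Expanding the exponentials shows that the law of $(u,w)$ is a nonnegative combination of terms $g(u)g(w)$ with $g$ real. Hence the expectation $[f,g]$ of $f(u)g(w)$ is a symmetric positive semidefinite bilinear form.

Put $s_{\mathbf m}(u)=\sin(\mathbf m\cdot u)$. Then $\langle\chi_{\mathbf m}\rangle-\langle\chi_{\mathbf m}\rangle'=2[s_{\mathbf m},s_{\mathbf m}]$. Both measures are invariant under $\alpha\mapsto-\alpha$, so $\langle\chi_{\mathbf a}\rangle\langle\chi_{\mathbf b}\rangle'-\langle\chi_{\mathbf b}\rangle\langle\chi_{\mathbf a}\rangle'$ is the expectation of
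\[
\cos(\mathbf a\cdot\alpha+\mathbf b\cdot\alpha')-\cos(\mathbf b\cdot\alpha+\mathbf a\cdot\alpha')=2s_{\mathbf a+\mathbf b}(u)\,s_{\mathbf a-\mathbf b}(w).
\]
The lemma follows from the Cauchy--Schwarz inequality and $[s_{\mathbf a+\mathbf b},s_{\mathbf a+\mathbf b}]\leq1$.
\end{proof}

Since $\one_{\alpha_x=\alpha_y}=q^{-1}\sum_{j=0}^{q-1}\cos(j(\alpha_x-\alpha_y))$, the lemma applies to Potts interactions. For an edge $e=xy$ let $D_e=\langle\one_{\alpha_x=\alpha_y}\rangle-\langle\one_{\alpha_x=\alpha_y}\rangle'$. Every $j$ contributes a nonnegative amount to $D_e$, and keeping only $j=1$ gives
\begin{equation}\label{eq-Wronskian}
(M_xM'_y-M_yM'_x)^2\leq2qD_e.
\end{equation}
Here we may take $M_x=\langle\cos(\alpha_x-\alpha_z)\rangle$ for a fixed $z$, or $M_x=\langle\cos\alpha_x\rangle$, with $M'_x$ the same average under $\langle\cdot\rangle'$. Vertices whose angle is frozen at $0$ are allowed; they correspond to the zero vector.

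\begin{lemma}\label{lem-two-point}
For all $x,y\in\Lambda_{2r}$ we have $\phi^\fr_{\Lambda_\ell,\beta_2}(x\conn y)\geq\theta^2/2$.
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle'$ be the free Potts measure on $\Lambda_n$ at inverse temperature $s$, and let $\langle\cdot\rangle$ be this measure conditioned on all spins of $\partial\Lambda_n$ being equal. The conditioning is a limit of ferromagnetic couplings, so \eqref{eq-Wronskian} applies. Moreover,
\[
D_e=(1-e^{-s})^{-1}\big(\phi^\wi_{\Lambda_n,s}(e\text{ open})-\phi^\fr_{\Lambda_n,s}(e\text{ open})\big),
\]
which decreases when the box is enlarged. The logarithm of the probability of the conditioning event lies in $[-|\partial\Lambda_n|\log q,0]$, and its derivative in $s$ is $\sum_eD_e$. Taking $n=\lfloor\ell/4\rfloor$, we find $s\in[\beta_1,\beta_2]$ and an edge with $D_e\leq C/(\ell t)$. A lattice automorphism which takes this edge to an edge of $E(\Lambda_{2r})$ maps $\Lambda_n$ into $\Lambda_\ell$. Therefore, for the measures on $\Lambda_\ell$ at this $s$, we have $D_e\leq C/(\ell t)$ for all $e\in E(\Lambda_{2r})$.

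For these measures let $M_z=\langle\cos(\alpha_z-\alpha_x)\rangle$. Then $M_z\geq\theta^2$ by FKG, and $M'_z=\phi^\fr_{\Lambda_\ell,s}(x\conn z)$. The ratio $M'_z/M_z$ equals $1$ at $z=x$. By \eqref{eq-Wronskian} it changes by at most $C\theta^{-4}(\ell t)^{-1/2}$ along each edge of $E(\Lambda_{2r})$. Thus $M'_y/M_y\geq1-Ct^{-9/2}r^{-1/2}\geq1/2$, and monotonicity in $s$ completes the proof.
\end{proof}

\begin{lemma}\label{lem-existence}
We have $\phi^\wi_{\beta_2}(\Lambda_r\nconn\infty)\leq e^{-\sqrt r}$.
\end{lemma}

\begin{proof}
Let $n>r$, and let $\langle\cdot\rangle_0$ be the Potts measure on $\Lambda_n$ at inverse temperature $s$ with the angles on $\partial\Lambda_n$ frozen at $0$. Put $X=\sum_{x\in\Lambda_r}\cos\alpha_x$ and $\lambda=c_0t^7r^{-2}$, where $c_0$ is a small constant. Let $\langle\cdot\rangle$ and $\langle\cdot\rangle'$ be the tilts of $\langle\cdot\rangle_0$ by $e^{\lambda X}$ and $e^{-\lambda X}$. The logarithm of the ratio of their partition functions is at most $2\lambda|\Lambda_r|$ in absolute value, and its derivative in $s$ is $\sum_eD_e$. So we can fix $s\in[\beta_1,\beta_2]$ with $\sum_eD_e\leq C\lambda r^d/t$.

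Let $M_x=\langle\cos\alpha_x\rangle$. Lemma~\ref{lem-Ginibre} gives $M_x\geq\langle\cos\alpha_x\rangle_0\geq\theta$ and $f_x:=1-M'_x/M_x\geq0$. The function $f$ vanishes on $\partial\Lambda_n$, and we extend it by zero. H\"older's inequality, the Sobolev inequality $\|f\|_{2d/(d-2)}\leq C\|\nabla f\|_2$ on $\Z^d$, and \eqref{eq-Wronskian} yield
\[
\frac1{|\Lambda_r|}\sum_{x\in\Lambda_r}f_x^2\leq Cr^{2-d}\sum_{x\sim y}(f_x-f_y)^2\leq Cr^{2-d}\theta^{-4}\sum_eD_e\leq Cc_0t^2\leq\frac{\theta^2}4.
\]
Since $M'_x\geq\theta-f_x$, it follows that $\langle X\rangle'\geq\theta|\Lambda_r|/2$.

In the Edwards--Sokal coupling for $\langle\cdot\rangle_0$, the conditional mean of $X$ given $\omega$ vanishes when $\Lambda_r\nconn\partial\Lambda_n$. Two applications of Jensen's inequality give
\[
\phi^\wi_{\Lambda_n,s}(\Lambda_r\nconn\partial\Lambda_n)\leq\langle e^{-\lambda X}\rangle_0=\frac1{\langle e^{\lambda X}\rangle'}\leq e^{-\lambda\langle X\rangle'}\leq e^{-ct^8r^{d-2}}\leq e^{-\sqrt r}.
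\]
Hence $\phi^\wi_{\Lambda_n,\beta_2}(\Lambda_r\nconn\partial\Lambda_m)\leq e^{-\sqrt r}$ for $r<m\leq n$. Let $n\to\infty$ and then $m\to\infty$.
\end{proof}

\subsection{Merging large clusters by sprinkling}

Call a vertex $x$ \emph{long} if $x\conn\partial\Lambda_{3R}(x)$. Let $\mathcal D(\Sigma)$ be the event that $\Lambda_r(z)\conn\partial\Lambda_{5R}(z)$ for every $z\in\Sigma^{(2R)}$. On this event each of these boxes $\Lambda_r(z)$ contains a long vertex.

\begin{lemma}\label{lem-sprinkling}
Let $\Sigma$ be connected, let $\Omega\supset\Sigma^{(7R)}$ be finite, let $\xi$ be any boundary condition and let $s\geq\beta_2$. There is a coupling of $\omega\sim\phi^\xi_{\Omega,s}$ and $\tilde\omega\sim\phi^\xi_{\Omega,s+\tau}$ with $\omega\subset\tilde\omega$ and with the following property. Given any $\omega\in\mathcal D(\Sigma)$, with probability at least $1-|\Sigma|e^{-r}$ all vertices of $\Sigma^{(r)}$ that are long in $\omega$ are connected to each other by $\tilde\omega$-open paths in $\Sigma^{(3R)}$.
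\end{lemma}

\begin{proof}
List the triples $(z,x,y)$ with $z\in\Sigma^{(2R)}$ and $x,y\in\Lambda_{2r}(z)$. Starting from $\phi^\xi_{\Omega,s}$, for each triple in turn multiply the odds $p_e/(1-p_e)$ on $E(\Lambda_\ell(z))$ by $1+\rho$, where $\rho=ctr^{-5d}$. Each edge is affected at most $Cr^{5d}$ times. For small $c$ the final measure is therefore dominated by $\phi^\xi_{\Omega,s+\tau}$.

Consider one step, from $\phi$ to $\phi'$, and let $A=\{x\conn y\text{ in }\Lambda_\ell(z)\}$. The probability measure proportional to $(1+\rho\one_A)\phi$ has a decreasing density with respect to $\phi'$, so by FKG it is dominated by $\phi'$. It equals $(1-\rho')\phi+\rho'\phi(\cdot\mid A)$, where
\[
\rho'=\frac{\rho\phi(A)}{1+\rho\phi(A)}\geq r^{-6d}
\]
by Lemma~\ref{lem-two-point}. Also $\phi(\cdot\mid A)$ dominates $\phi$. Thus we can toss a new independent coin with success probability $\rho'$, and then enlarge a sample of $\phi$ to a sample of $\phi'$ which lies in $A$ if the coin succeeds. Composing the steps gives a coupling $\omega\subset\tilde\omega$ with one coin per triple. The coins are independent of each other and of $\omega$, and a success for $(z,x,y)$ implies that $x$ and $y$ are $\tilde\omega$-connected in $\Lambda_\ell(z)$.

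Fix $\omega\in\mathcal D(\Sigma)$ and $z_0\in\Sigma$. We merge classes of vertices in $r$ rounds. The initial classes are the clusters of $\omega$ in $\Lambda_{2R}(z_0)$ that meet $\partial\Lambda_{2R}(z_0)$. Let $n_i=2R-2ir^{7d}$. In round $i$ we examine the coins with $n_i<|z-z_0|\leq n_i+r^{7d}$. For each success we merge the classes of $x$ and $y$, if both belong to a class. Let $N_i$ be the number of classes meeting $\Lambda_{n_i}(z_0)$ after round $i$.

Suppose that before round $i$ at least two classes meet $\Lambda_{n_i}(z_0)$, and let $\mathcal C$ be one of them. Each sphere $\partial\Lambda_n(z_0)$ with $n_i<n\leq n_i+r^{7d}$ is connected and meets both $\mathcal C$ and another class. Each of its points is within distance $r$ of some class, since $\omega\in\mathcal D(\Sigma)$. So the sphere contains a point $z$ such that $\Lambda_{r+1}(z)$ meets both $\mathcal C$ and another class. Hence $\mathcal C$ merges with another class meeting $\Lambda_{n_{i-1}}(z_0)$, except with probability at most $(1-r^{-6d})^{r^{7d}}\leq e^{-r^d}$.

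By a union bound, with probability at least $1-e^{-r}$ we have $N_i\leq\max\{1,N_{i-1}/2\}$ for all $i\leq r$. Since $N_0\leq2^r$ and $n_r\geq R$, all long vertices of $\Lambda_R(z_0)$ are then $\tilde\omega$-connected in $\Lambda_{3R}(z_0)$. Take a union bound over $z_0\in\Sigma$. For adjacent $z_0,z_1\in\Sigma$ the boxes $\Lambda_R(z_0)$ and $\Lambda_R(z_1)$ share a long vertex, and the lemma follows.
\end{proof}

\subsection{From wired to free boundary conditions}

\begin{lemma}\label{lem-free}
Let $r^{9d}\leq n\leq4L$, and let $A$ be an increasing event depending on $E(\Lambda_n)$. Then $\phi^\fr_{\Lambda_{2n},\beta_4}(A)\geq\phi^\wi_{\beta_2}(A)$ up to a negligible error.
\end{lemma}

\begin{proof}
For partitions $\xi,\xi'$ of $\partial\Lambda_m$, let $\xi\vee\xi'$ be their finest common coarsening. Let $\Delta(\xi,\xi')$ be the number of classes of $\xi'$ minus the number of classes of $\xi\vee\xi'$. We claim that $\tilde\omega\sim\phi^\xi_{\Lambda_m,\beta_3}$ and $\omega'\sim\phi^{\xi'}_{\Lambda_m,\beta_4}$ can be coupled so that
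\begin{equation}\label{eq-defect}
\text{the mean of }|\tilde\omega\setminus\omega'|\text{ is at most }\tau^{-1}\Delta(\xi,\xi')\log q.
\end{equation}
Indeed, $0\leq k^{\xi'}-k^{\xi\vee\xi'}\leq\Delta$. So the logarithm of the ratio of the partition functions of $\phi^{\xi\vee\xi'}_{\Lambda_m,s}$ and $\phi^{\xi'}_{\Lambda_m,s}$ lies in $[-\Delta\log q,0]$. Its derivative in $s$ is $(1-e^{-s})^{-1}$ times the difference of the mean numbers of open edges. For some $s\in[\beta_3,\beta_4]$, a monotone coupling of these two measures therefore has at most $\tau^{-1}\Delta\log q$ disagreements on average. The first measure dominates $\phi^\xi_{\Lambda_m,\beta_3}$ and the second is dominated by $\phi^{\xi'}_{\Lambda_m,\beta_4}$. This proves \eqref{eq-defect}.

Now suppose that $\omega\sim\phi^\wi_{\Lambda_{2n},\beta_2}$ and $\omega'\sim\phi^\fr_{\Lambda_{2n},\beta_4}$ have been coupled outside $E(\Lambda_m)$. Let $\xi,\xi'$ be the boundary conditions they induce on $\partial\Lambda_m$, and let $\Delta_m$ be the mean of $\Delta(\xi,\xi')$. Given $\xi,\xi'$, sample $\tilde\omega$ and $\omega'$ on $E(\Lambda_m)$ as in \eqref{eq-defect}. There is a deterministic $j\in\{1,\dots,r\}$ such that, with $m'=m-16jR$, the shell $\mathcal S=E(\Lambda_{m'+16R})\setminus E(\Lambda_{m'})$ contains on average at most $\Delta_m\log q/(\tau r)\leq\Delta_m/2$ edges of $\tilde\omega\setminus\omega'$. Given $\tilde\omega$, sample $\omega$ on $E(\Lambda_m)$ according to the coupling of Lemma~\ref{lem-sprinkling}, with $s=\beta_2$ and $\Sigma=\partial\Lambda_{m'+8R}$.

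Both $\omega$ and $\omega'$ have the correct laws. By Lemma~\ref{lem-existence}, the event $\mathcal D(\Sigma)$ and the conclusion of Lemma~\ref{lem-sprinkling} hold except with negligible probability. Suppose they hold, and take two vertices in the same class of the partition that $\omega$ induces on $\partial\Lambda_{m'}$. Either they are $\omega$-connected in $\mathcal S$, or each of them is $\omega$-connected across $\mathcal S$, and thus to a long vertex of $\Sigma$. In both cases they are $\tilde\omega$-connected in $\mathcal S$. So adding the edges of $(\tilde\omega\setminus\omega')\cap\mathcal S$ to $\omega'$ produces a partition of $\partial\Lambda_{m'}$ coarser than both induced partitions. Each added edge reduces the number of classes by at most one. Therefore $\Delta_{m'}\leq\Delta_m/2$ up to a negligible error.

Start from $m=2n$ and perform this step $r$ times, each time keeping only the edges outside $E(\Lambda_{m'})$. We end at some $m\geq2n-16r^2R\geq n$ with $\Delta_m$ negligible. When $\Delta(\xi,\xi')=0$ the partition $\xi'$ is coarser than $\xi$, so $\phi^{\xi'}_{\Lambda_m,\beta_4}(A)\geq\phi^\xi_{\Lambda_m,\beta_2}(A)$. Averaging, and using $\phi^\wi_{\Lambda_{2n},\beta_2}(A)\geq\phi^\wi_{\beta_2}(A)$, proves the lemma.
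\end{proof}

\subsection{Proof of Proposition~\ref{prop-unique}}

The measure $\phi$ dominates $\phi^\fr_{\Lambda_{8L},\beta_4}$. So Lemma~\ref{lem-free} with $n=4L$ gives the second inequality. Together with Lemma~\ref{lem-existence} it also shows that $\phi([0,L)^d\nconn\partial\Lambda_{4L})$ is negligible.

For uniqueness, fix $x,y\in\Lambda_{2L}$. For $n\geq2L$ let $\mathcal A_n$ be the event that, inside $\Lambda_n$, both are connected to $\partial\Lambda_n$ but not to each other. These events decrease in $n$. We will show that for $2L+W\leq m\leq3L-W$,
\begin{equation}\label{eq-layer}
\hat\phi(\mathcal A_{m+W})\leq1-r^{-13d},
\end{equation}
where $\hat\phi$ is $\phi$ conditioned on an arbitrary configuration on $E(\Lambda_{m-W})$. Iterating over $\lfloor L/(2W)\rfloor$ layers gives $\phi(\mathcal A_{3L})\leq e^{-r^d/3}$, and a union bound over $x,y$ then completes the proof.

In the proof of \eqref{eq-layer}, connections and clusters are taken inside $\Lambda_{m+W}$. We may assume that $\hat\phi(x\conn\partial\Lambda_m)$ and $\hat\phi(y\conn\partial\Lambda_m)$ are both at least $1/2$. Let
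\[
\Sigma=\{z:\big||z|-m\big|\leq r\ell\},\qquad\Omega=\{z:\big||z|-m\big|<W\}.
\]
By Lemma~\ref{lem-existence} and Lemma~\ref{lem-free} with $n=r^{9d}$, the event $\mathcal D(\Sigma)$ fails under $\phi^\fr_{\Omega,\beta_4}$ with negligible probability. Call a cluster \emph{dense} if it meets $\Lambda_r(z)$ for all $z\in\Sigma$. By Lemma~\ref{lem-sprinkling}, a dense cluster exists with probability at least $3/4$ under $\phi^\fr_{\Omega,\beta}$, and hence under $\hat\phi$. Fix $z_*\in\Sigma$. Then there is $b\in\Lambda_r(z_*)$ such that
\[
\hat\phi(F)\geq\frac1{4|\Lambda_r|},\qquad\text{where }F=\{x\conn\partial\Lambda_m\text{ and the cluster of }b\text{ is dense}\}.
\]

We next bound $\hat\phi(x\conn b)$ from below. Give each vertex $z$ the weight $\psi(z)=2^{-||z|-m|/\ell}$. Let $\Psi_z$ be the maximum of $1$ and the weight of the cluster of $x$ in $\omega\setminus E(\Lambda_\ell(z))$. Let $I_z$ be the indicator that $x\nconn b$ in $\omega\setminus E(\Lambda_\ell(z))$. On $F$ the cluster of $x$ has weight at least $1$, while $\Lambda_{3L}\setminus\Sigma$ has weight at most $|\Lambda_{3L}|2^{-r}\leq1/2$. So at least half of the weight of that cluster lies in $\Sigma$, and
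\[
\one_{F\cap\{x\nconn b\}}\leq2\sum_{z\in\Sigma}\ \sum_{z'\in\Lambda_r(z)}\one_{\{x\conn z,\ b\conn z'\}}\frac{I_z\psi(z)}{\Psi_z}.
\]
Condition on the edges outside $E(\Lambda_\ell(z))$, which determine $I_z$ and $\Psi_z$. By FKG and Lemma~\ref{lem-two-point}, the conditional probability of $x\conn b$ is at least $\theta^2/2$ times that of $\{x\conn z,\ b\conn z'\}$. Hence
\begin{equation}\label{eq-gluing}
\hat\phi(F,\ x\nconn b)\leq\frac{4|\Lambda_r|}{\theta^2}\,\hat\phi\Big[\one_{x\conn b}\sum_{z\in\Sigma}\frac{I_z\psi(z)}{\Psi_z}\Big].
\end{equation}

To bound the last sum, take a self-avoiding open path $x=x_0,x_1,\dots$ ending at $b$. Put $s_i=\sum_{j\leq i}\psi(x_j)$ and $s_{-1}=0$. If $I_z=1$ the path enters $\Lambda_\ell(z)$; let $x_i$ be its first vertex there. Then $\Psi_z\geq\max\{1,s_i\}$ and $\psi(z)\leq2\psi(x_i)$. Each $i$ arises from at most $|\Lambda_\ell|$ points $z$. So the sum is at most
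\[
2|\Lambda_\ell|\sum_i\frac{s_i-s_{i-1}}{\max\{1,s_i\}}\leq2|\Lambda_\ell|\,(1+\log|\Lambda_{3L}|).
\]
With \eqref{eq-gluing} this gives $\hat\phi(F)\leq C\theta^{-2}r^{4d}(\log r)\,\hat\phi(x\conn b)$, and so $\hat\phi(x\conn b)\geq r^{-6d}$.

In the same way $\hat\phi(y\conn b')\geq r^{-6d}$ for some $b'\in\Lambda_r(z_*)$. Lemma~\ref{lem-two-point} gives $\hat\phi(b\conn b')\geq r^{-d}$. By FKG, $\hat\phi(x\conn y)\geq r^{-13d}$, which proves \eqref{eq-layer}. \qed

\section{Long range order below the critical temperature}\label{sec-order}

In this section we prove Theorem~\ref{thm-order}. After a translation the vertex in the theorem is $o$, and the domain is a box $\Lambda$ containing $o$. For $v\in\Lambda$ put
\[
a_v(k)=\exp\Big(\beta\epsilon\big(h_{k,v}-\max_jh_{j,v}\big)\Big)\in(0,1],\qquad\eta_v=\min\Big\{1,\ \epsilon\max_k|h_{k,v}|\Big\}.
\]
For $v\notin\Lambda$ put $a_v\equiv1$ and $\eta_v=0$. Let $\mathcal Z(a)$ be the partition function of the Potts model on $\Lambda$ with boundary color $1$ and the additional weight $\prod_va_v(\sigma_v)$. The corresponding measure is $\mu^1_{\beta,\Lambda,\epsilon h}$. Let $\mathcal F(a)=\beta^{-1}\log\mathcal Z(a)$.

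To \emph{erase} the field at $v$ means to replace $a_v$ by $1$. Whatever the weights at the other vertices,
\begin{equation}\label{eq-erase}
\text{erasing the field at $v$ increases $\mathcal F$ by an amount in }[0,C_1\eta_v],
\end{equation}
where $C_1=2d+\beta_c^{-1}\log q$. Indeed, the old partition function divided by the new one is the mean of $a_v(\sigma_v)$ in the new system. This mean is at least $e^{-2\beta\eta_v}$ if $\eta_v<1$. It is always at least $q^{-1}e^{-2d\beta}$, since every color has at least this probability.

For $x\in\Z^d$ define the block $B_x=Lx+[0,L)^d\cap\Z^d$. For $\Gamma\subset\Z^d$ let $B(\Gamma)=\bigcup_{x\in\Gamma}B_x$ and $U(\Gamma)=B(\Gamma^{(4)})$. The \emph{exterior} of a finite set $\Gamma$ is the infinite component of its complement. Let $\mathfrak A$ be the family of finite connected sets whose exterior does not contain all of $\Lambda_9$. A set in $\mathfrak A$ of size $n$ lies in $\Lambda_{n+9}$, so there are at most $e^{Cn}$ such sets.

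A \emph{labeling} of $\Gamma$ is a map $\pi:\Z^d\to\Z_q$ which is zero on $\Gamma$ and on its exterior, and constant on every other component of $\Z^d\setminus\Gamma$. There are at most $q^{2d|\Gamma|}$ labelings. For any map $\pi:\Z^d\to\Z_q$, define the rotated field by $a^\pi_v(k)=a_v(k+\pi(x))$ for $v\in B_x$.

\subsection{Upper tail for the change of free energy}

The next lemma adapts the multiscale bound of \cite{FFS84,DZ24} to several holes and to general disorder.

\begin{lemma}\label{lem-disorder}
Let $c_1=49^{-d}/4$. If $\kappa$ is large and $\delta\leq t^\kappa$, then with $\P$-probability at least $1-t^3$ the following holds for all $\Gamma\in\mathfrak A$ and all labelings $\pi$ of $\Gamma$:
\[
\mathcal F(a^\pi)-\mathcal F(a)\leq c_1|\Gamma|\qquad\text{and}\qquad C_1\sum_{v\in U(\Gamma)}\eta_v\leq c_1|\Gamma|.
\]
\end{lemma}

\begin{proof}
Let $S=C_2\log(1/t)$ with $C_2$ large. Choose $\kappa$ so large that $4C_1^2S^2e^{2C_1S}L^d\delta\leq1$. Since $\E e^{SC_1\eta_v}\leq\exp(\delta e^{SC_1})$, the second inequality fails for a given $\Gamma$ with probability at most $e^{(C-c_1S)|\Gamma|}$. The sum of these probabilities over $\mathfrak A$ is at most $t^3/2$.

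For the first inequality, let $\pi,\pi':\Z^d\to\Z_q$ differ at $m$ sites. We claim that
\begin{equation}\label{eq-mgf}
\E\exp\big(s(\mathcal F(a^\pi)-\mathcal F(a^{\pi'}))\big)\leq e^{s^2m}\qquad\text{for }0\leq s\leq S.
\end{equation}
Condition on the field outside these $m$ blocks. By rotation invariance, $\mathcal F(a^\pi)$ and $\mathcal F(a^{\pi'})$ have the same conditional law. Reveal the remaining vectors $h_v$ one at a time. By \eqref{eq-erase}, each martingale increment of $\mathcal F(a^\pi)$ is bounded by $C_1$ and has conditional variance at most $C_1^2\delta$. Since $e^y\leq1+y+y^2e^{|y|}$, its conditional exponential moments of orders $\pm2s$ are at most $\exp(4C_1^2s^2e^{2C_1S}\delta)\leq\exp(s^2L^{-d})$. Multiplying over the increments and applying the Cauchy--Schwarz inequality gives \eqref{eq-mgf}.

Let $\pi$ be a labeling of $\Gamma\in\mathfrak A$, where $|\Gamma|=n$. An edge along which $\pi$ changes is called a jump. Every jump has an endpoint in $\Gamma$, so there are at most $2dn$ jumps. Partition $\Z^d$ into dyadic cubes of side $2^k$. On each cube let $\pi_k$ be the most frequent value of $\pi$, with ties broken by a fixed rule. Thus $\pi_0=\pi$.

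Let $Q$ be one such cube or the union of two adjacent ones. Join each pair of points of $Q$ by the path which adjusts the coordinates in order. Each edge is used by at most $C2^{k(d+1)}$ paths, so
\[
|\{(x,y)\in Q^2:\pi(x)\neq\pi(y)\}|\leq C2^{k(d+1)}\,|\{\text{jumps in }E(Q)\}|.
\]
For one cube the left side is at least $2^{kd}|\{x\in Q:\pi(x)\neq\pi_k(x)\}|$. Hence $\pi_k$ and $\pi_{k+1}$ differ at no more than $C2^kn$ sites. For two adjacent cubes with different values of $\pi_k$ the left side is at least $(2^{kd}/q)^2$. Each such pair of cubes therefore contains at least $c2^{k(d-1)}$ jumps, and in particular meets $\Gamma$. As $d\geq3$, there are at most $m_k=C_3n4^{-k}$ such pairs. If $m_k<1$ then $\pi_k\equiv0$.

We now count the possibilities for $\pi_k$, given $n$, when $m_k\geq1$. For each pair of cubes as above, record a point of $\Gamma$ in one of them, the direction of the other cube, and the difference of the two values. These data determine $\pi_k$. Order the points along a depth-first traversal of $\Gamma$. Starting from $o$, their successive increments have total $\ell_1$-norm at most $Cn$. So the number of possibilities is at most
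\[
\sum_{m\leq m_k}(2dq)^m2^{dm}\binom{Cn+dm}{dm}\leq\exp\big(C(k+1)n4^{-k}\big).
\]
A bound of the same form holds for the pair $(\pi_k,\pi_{k+1})$.

Let $c_2=c_1(1-2^{-1/4})$, and apply \eqref{eq-mgf} with $s=S2^{-3k/2}$. The probability that some possible pair satisfies $\mathcal F(a^{\pi_k})-\mathcal F(a^{\pi_{k+1}})>c_2n2^{-k/4}$ is at most
\[
\exp\big(C(k+1)n4^{-k}+CS^2\iota\, n4^{-k}-c_2Sn2^{-7k/4}\big),
\]
where $\iota=4C_1^2e^{2C_1S}L^d\delta\leq S^{-2}$. Here we have kept the factor $\iota$ in the exponent of \eqref{eq-mgf}, whose proof gives the bound $e^{\iota s^2m}$. Since $S$ is large and $4^k\leq C_3n$, the last display is at most $\exp(-cSn2^{-7k/4})\leq\exp(-cSn^{1/8})$. For each $n$ there are at most $C\log(2n)$ values of $k$ to consider. The total probability is thus at most $t^3/2$ when $C_2$ is large. Outside this event, summing over $k$ gives the first inequality.
\end{proof}

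\subsection{Coarse-grained contours}

Let $\nu_a$ be the Edwards--Sokal measure with field $a$. With $p=1-e^{-\beta}$, it gives $(\sigma,\omega)$ the weight
\[
\one_{\{\sigma\text{ is constant on each cluster of }\omega\}}\prod_{e\in\omega}p\prod_{e\notin\omega}(1-p)\prod_va_v(\sigma_v),
\]
where the edges have at least one endpoint in $\Lambda$. The total weight is $\mathcal Z(a)$ times a constant independent of $a$. We declare all other edges open, and all vertices outside $\Lambda$ have color $1$. So there is one infinite cluster, and its color is $1$.

If $\beta\leq r^{1/4}$, call $x\in\Z^d$ \emph{good} when the translate of $\mathcal U$ by $Lx$ occurs. If $\beta>r^{1/4}$, call $x$ good when all edges of $E(\Lambda_{4L}(Lx))$ are open, which implies the same translate. Other sites are \emph{bad}. Under any FK measure on $E(\Lambda_{8L}(Lx))$ with couplings in $[\beta,\infty]$,
\begin{equation}\label{eq-bad}
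\text{the probability that $x$ is bad is at most }\exp(-\beta/2-r^{1/5}).
\end{equation}
In the first case this follows from Proposition~\ref{prop-unique}. In the second it holds because each edge is closed with probability at most $qe^{-\beta}$.

For a good site $x$, exactly one cluster contains a path from $\Lambda_{2L}(Lx)$ to $\partial\Lambda_{3L}(Lx)$. We call it the \emph{main cluster} of $x$. Good sites $x,y$ with $|x-y|=1$ have the same main cluster, since a path from $B_y$ to $\partial\Lambda_{4L}(Ly)$ belongs to both. A \emph{contour} is a connected component of $\bigcup_{x\text{ bad}}\Lambda_8(x)$, which is a finite set.

For a labeling $\pi$ of $\Gamma$ and $j\in\Z_q$, let $\mathcal B(\Gamma,\pi,j)$ be the following event: for all $x\notin\Gamma^{(4)}$, every vertex of $B_x$ that is connected to $B(\Gamma)$ has color $j+\pi(x)$.

\begin{lemma}\label{lem-contour}
Let $\Gamma$ be finite and connected.
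\begin{enumerate}
\item[(i)] If $\Gamma$ is a contour, then $\mathcal B(\Gamma,\pi,j)$ occurs for some $\pi$ and $j$.
\item[(ii)] Let $\hat a$ be a field which is erased on $U(\Gamma)$. Under $\nu_{\hat a}(\cdot\mid\mathcal B(\Gamma,0,j))$, the law of $\omega$ on $E(B(\Gamma))$ is a mixture of FK measures with couplings in $\{\beta,\infty\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\mathcal H$ be a component of $\Z^d\setminus\Gamma$. The sites of $\mathcal H$ adjacent to $\Gamma$ are good. As $\Gamma$ is finite and connected, they form a connected set for $\ell_\infty$-adjacency \cite{Timar13}. So they have a common main cluster. Consider an open path from $B(\Gamma)$ to $B_x$, where $x\in\mathcal H\setminus\Gamma^{(4)}$. After its last visit to $B(\Gamma)$ it enters a block $B_y$ with $y\in\mathcal H$ adjacent to $\Gamma$, and it ends outside $\Lambda_{3L}(Ly)$. It therefore belongs to the common main cluster. Choose $j$ and $\pi$ so that, on each $\mathcal H$, the value of $j+\pi$ is the color of this cluster.

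(ii) Condition on $\omega$ outside $E(B(\Gamma))$ and on $\sigma$ outside $U(\Gamma)$. These determine whether $\mathcal B(\Gamma,0,j)$ occurs. If it does, then no configuration on $E(B(\Gamma))$ can connect revealed spins of different colors. Summing over the remaining spins gives a factor $q$ for each cluster contained in $U(\Gamma)$, and a factor $1$ for every other cluster. The result is an FK measure. Its boundary condition identifies two vertices of $B(\Gamma)$ if the revealed edges connect them to each other, or connect both of them to $\Z^d\setminus U(\Gamma)$. Edges with no endpoint in $\Lambda$ have coupling $\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-order}}

Fix a field satisfying the conclusion of Lemma~\ref{lem-disorder}. Let $\mathcal N$ be the event that no contour belongs to $\mathfrak A$. We first show that
\begin{equation}\label{eq-no-contour}
\nu_a(\mathcal N)\geq1-t^3.
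\end{equation}

Fix $\Gamma\in\mathfrak A$ of size $n$, a labeling $\pi$ and a color $j$. Let $\hat a$ be $a^\pi$ erased on $U(\Gamma)$. By Lemma~\ref{lem-disorder} and \eqref{eq-erase}, $\mathcal Z(\hat a)\leq e^{2c_1\beta n}\mathcal Z(a)$.

Take $(\sigma,\omega)\in\mathcal B(\Gamma,\pi,j)$ and a cluster not contained in $U(\Gamma)$. Then $\pi$ takes a single value on the blocks outside $U(\Gamma)$ that this cluster meets. Indeed, either the cluster avoids $B(\Gamma)$, in which case its blocks lie in one component of $\Z^d\setminus\Gamma$, or the value is its color minus $j$. Subtract this value from the color of the cluster. Doing so for all such clusters defines an injection from $\mathcal B(\Gamma,\pi,j)$ to $\mathcal B(\Gamma,0,j)$ which preserves $\omega$ and the color of the infinite cluster. Since $a_v\leq1$, the weight of the image under $\hat a$ is at least the weight of the original under $a$. Thus
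\[
\nu_a\big(\Gamma\text{ is a contour},\ \mathcal B(\Gamma,\pi,j)\big)\leq e^{2c_1\beta n}\,\nu_{\hat a}\big(\Gamma\text{ is a contour},\ \mathcal B(\Gamma,0,j)\big).
\]

If $\Gamma$ is a contour, take a maximal set of bad sites in $\Gamma$ at mutual distances at least $17$. Every site of $\Gamma$ is within distance $24$ of this set, so it has at least $49^{-d}n=4c_1n$ elements. The corresponding boxes $\Lambda_{8L}(Lx)$ are disjoint and lie in $B(\Gamma)$. There are at most $2^n$ choices for the set. By Lemma~\ref{lem-contour}(ii) and \eqref{eq-bad}, the right side above is at most
\[
e^{2c_1\beta n}\,2^n\exp\big(-4c_1n(\beta/2+r^{1/5})\big)=2^n\exp(-4c_1r^{1/5}n).
\]
There are at most $e^{Cn}$ triples $(\Gamma,\pi,j)$ with $|\Gamma|=n$. Summing over them and over $n$, and using Lemma~\ref{lem-contour}(i), gives \eqref{eq-no-contour}.

On $\mathcal N$, every $x\in\Lambda_9$ lies in the exterior of all contours, and in particular is good. Its main cluster is infinite. To see this, follow a straight ray from $x$. Whenever the next site belongs to a contour $\Gamma$, jump to the site after the last visit of the ray to $\Gamma$. Both ends of the jump are adjacent to $\Gamma$ and lie in its exterior, so they have the same main cluster, as in Lemma~\ref{lem-contour}(i). They are joined by a path through $\Gamma$, so the new site is also in the exterior of all other contours. Eventually we reach sites far from $\Lambda$, whose main cluster is the infinite one.

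If $\beta>r^{1/4}$, then on $\mathcal N$ the origin belongs to the infinite cluster, and \eqref{eq-no-contour} proves the theorem.

Suppose that $\beta\leq r^{1/4}$, and let $a^0$ be $a$ erased on $U(\Lambda_8)$. For large $\kappa$, Markov's inequality gives $\beta C_1\sum_{v\in U(\Lambda_8)}\eta_v\leq t^3$ with $\P$-probability at least $1-t^3$. In that case $\nu_a\leq e^{t^3}\nu_{a^0}$ by \eqref{eq-erase}. So the two measures are within total variation distance $t^3$, and $\nu_{a^0}(\mathcal N)\geq1-2t^3$.

The last-visit argument in Lemma~\ref{lem-contour}(i) shows that $\mathcal N\subset\mathcal B(\Lambda_8,0,1)$. Hence Lemma~\ref{lem-contour}(ii) and Proposition~\ref{prop-unique} give
\[
\nu_{a^0}(o\conn\partial\Lambda_{3L})\geq(1-2t^3)(\theta-e^{-r^{1/3}})\geq\theta-3t^3.
\]
On $\mathcal N\cap\{o\conn\partial\Lambda_{3L}\}$ we have $\sigma_o=1$. If $o\nconn\partial\Lambda_{3L}$, the cluster of $o$ carries no field under $a^0$, so its color is uniform given $\omega$. Therefore, for $k\neq1$,
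\[
\nu_a(\sigma_o=k)\leq3t^3+\frac{1-\theta+3t^3}q\leq\frac{1-\theta}q+t^2.
\]
The fields we have excluded have $\P$-probability at most $2t^3\leq t^2$. \qed

\section{At and above the critical temperature}\label{sec-converse}

\subsection{Proof of Theorem~\ref{thm-high}}

In this proof constants may depend on $\beta$. We use the notation of Section~\ref{sec-order}, with an arbitrary boundary color. For a cluster $\mathcal C$, let $\rho_{\mathcal C}$ be the law of its color given $\omega$. Let $b_{\mathcal C}=\prod_{u\in\mathcal C}\min_ka_u(k)$ if $\mathcal C$ is finite, and $b_{\mathcal C}=0$ for the infinite cluster.

Given all other edges, the odds that an edge is open are $e^\beta-1$ if its endpoints are already connected. If they lie in distinct clusters $\mathcal C,\mathcal C'$, the odds are $(e^\beta-1)\sum_k\rho_{\mathcal C}(k)\rho_{\mathcal C'}(k)$. Since $\rho_{\mathcal C}\geq b_{\mathcal C}/q$ pointwise,
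\[
\sum_k\rho_{\mathcal C}(k)\rho_{\mathcal C'}(k)\leq\frac1q+\Big(1-\frac1q\Big)(1-b_{\mathcal C})(1-b_{\mathcal C'}).
\]
Compare with the model with boundary color $1$ and field $\bar a_u(1)=1$, $\bar a_u(k)=(\min_ia_u(i))^q$ for $k\neq1$. There the same sum equals the right side with each $1-b$ replaced by $(1-b^q)/(1+(q-1)b^q)$. This quantity is at least $1-b$, and it increases with the cluster. By Holley's criterion \cite{Grimmett06}, the edge configuration $\bar\omega$ under $\nu_{\bar a}$ dominates the edge configurations for both boundary colors $j$ and $j'$. The domination persists when we condition on ordered configurations on any set of edges.

We use the exploration coupling of \cite{Newman94}. Explore the infinite cluster of $\bar\omega$ from outside $\Lambda_N$, one edge at a time, and sample each edge in the three models with a common uniform variable. At the end, all edges leaving the cluster are closed in all three models. The spins of the two original models then have the same conditional law on the remaining vertices. So the absolute difference in the theorem is at most $\nu_{\bar a}(v\conn\Lambda_N^c)$.

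By \cite{DRT19}, $\phi^\wi_{\Lambda_n,\beta}(o\conn\partial\Lambda_n)\leq e^{-cn}$ for $\beta<\beta_c$. Let $\Lambda_{2n}(z)\subset\Lambda_N$. Given the edges outside this box, $\bar\omega$ is dominated inside it by the measure in which $\partial\Lambda_{2n}(z)$ is attached to the infinite cluster. If $\sum_{u\in\Lambda_{2n}(z)}\eta_u\leq c'$ for a small constant $c'$, the latter measure has density at most $2$ with respect to $\phi^\wi_{\Lambda_{2n}(z),\beta}$. Hence the conditional probability of $\Lambda_n(z)\conn\partial\Lambda_{2n}(z)$ is at most
\[
Y_z=Cn^de^{-cn}+\one\Big\{\sum_{u\in\Lambda_{2n}(z)}\eta_u>c'\Big\}.
\]
The variables $Y_z$ are independent for disjoint boxes, and $\E Y_z\leq Cn^d(e^{-cn}+\delta)$.

An open path from $v$ to $\Lambda_N^c$ yields a self-avoiding path in $v+n\Z^d$, starting at $v$, of $m=\lfloor(N-|v|)/n\rfloor-2$ sites at which this crossing occurs. There are at most $(2d)^m$ such paths, and each contains at least $5^{-d}m$ sites with disjoint boxes. Taking $n$ large and then $\delta$ small gives $\E\,\nu_{\bar a}(v\conn\Lambda_N^c)\leq2^{-m}$. \qed

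\subsection{Proof of Theorem~\ref{thm-critical}}

We first recall why $\phi^\fr_{\beta_c}(o\conn\infty)=0$, following the argument for the Ising model in \cite{ADS15}. The infrared bound \cite{FSS76} applies to the Potts model, with colors represented by the vertices of a regular simplex (see \cite{BC03}). For $\beta<\beta_c$, where the Gibbs measure is unique, it bounds the Fourier transform of $x\mapsto\phi^\fr_\beta(o\conn x)$ at frequency $\mathbf k$ by $C/(\beta|\mathbf k|^2)$. Thus
\[
\sum_{x,y\in\Lambda_n}\phi^\fr_\beta(x\conn y)\leq Cn^{d+2}/\beta.
\]
This extends to $\beta_c$, because $\phi^\fr_\beta(x\conn y)$ is left-continuous in $\beta$. By FKG and uniqueness of the infinite cluster \cite{Grimmett06}, each term is at least $\phi^\fr_\beta(o\conn\infty)^2$. Since $d+2<2d$, the claim follows.

Let $f_N(\gamma)$ be $|\Lambda_N|^{-1}$ times the expected logarithm of the partition function at inverse temperature $\beta$, with boundary color $1$ and weights $e^{\gamma h_{\sigma_v,v}}$. Our model has $\gamma=\beta\epsilon$. Let $Q_N(\gamma)$ be the average in the statement of the theorem, and put $b=1-1/q$, so that $0\leq Q_N\leq b$. The function $f_N$ is convex, and Gaussian integration by parts gives $f_N'(\gamma)=\gamma(b-Q_N(\gamma))$. Therefore
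\begin{equation}\label{eq-upper}
f_N(\gamma)-f_N(0)\leq\int_0^\gamma\min\big\{bs,\ \gamma(b-Q_N(\gamma))\big\}\,ds=\frac{b\gamma^2}2-\frac{\gamma^2Q_N(\gamma)^2}{2b}.
\end{equation}

For a lower bound, replace $\beta$ by $\beta_c$ and the boundary condition by the free one, keeping $\gamma$ fixed. This changes $f_N$ by at most $C|\beta-\beta_c|+C/N$. The ratio of the partition functions with and without field is then the mean under $\phi^\fr_{\Lambda_N,\beta_c}$ of
\[
\prod_{\text{clusters }\mathcal C}\ \frac1q\sum_k\exp\Big(\gamma\sum_{v\in\mathcal C}h_{k,v}\Big).
\]
Let $g(s)=\E\log(q^{-1}\sum_ke^{sh_{k,o}})$. Then $g\geq0$, and $g(s)=bs^2/2+o(s^2)$ as $s\to0$. Writing $\mathcal C_v$ for the cluster of $v$, Jensen's inequality gives
\[
f_N(\gamma)-f_N(0)\geq\frac1{|\Lambda_N|}\sum_{v\in\Lambda_N}\phi^\fr_{\Lambda_N,\beta_c}\Big[\frac{g(\gamma|\mathcal C_v|^{1/2})}{|\mathcal C_v|}\Big]-C|\beta-\beta_c|-\frac CN.
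\]
We have $\phi^\fr_{\Lambda_N,\beta_c}(|\mathcal C_v|>n)\leq\phi^\fr_{\beta_c}(|\mathcal C_o|>n)$, which tends to $0$ as $n\to\infty$. So the first term on the right is at least $b\gamma^2/2-o(\gamma^2)$ as $\gamma\to0$, uniformly in $N$. Comparing with \eqref{eq-upper}, we obtain
\[
\limsup_{N\to\infty}Q_N(\beta\epsilon)^2\leq o(1)+\frac{C|\beta-\beta_c|}{\epsilon^2}\qquad\text{as }\epsilon\to0,
\]
uniformly for $\beta$ near $\beta_c$. This proves the theorem. \qed

\end{document}
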